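\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cas}{Cas}
\DeclareMathOperator{\dist}{dist}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\H}{\mathbb H}
\newcommand{\g}{\mathfrak g}
\newcommand{\cL}{\mathcal L}
\newcommand{\VolC}{\Vol_{\C}}
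\newcommand{\dbar}{\partial_{\bar\zeta}}

\begin{document}
\title[Closed geodesics and complex volumes]{Closed geodesics and the complex volumes\\ of representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a geodesic link in a hyperbolic $3$--manifold. We classify, with constants independent of $N$, the boundary-unipotent $\PSL(N,\C)$--representations that are close to the principal one away from $L$. They are indexed by colorings of $L$ with dominant weights, and every coloring of bounded size occurs when $N$ is large. We compute their volumes and Chern--Simons invariants through order $1/N$. The leading correction to the principal value is $-\pi$ times the sum of the complex lengths of the components of $L$, weighted by the Casimir eigenvalues of their colors.
\end{abstract}
\maketitle

\section*{Introduction}

Zickert~\cite{Z} attached a complex volume $\VolC=\Vol+i\CS$ to each boundary-parabolic $\PSL(2,\C)$--representation of a $3$--manifold, and proposed the set of these numbers as an invariant. Garoufalidis, Thurston and Zickert~\cite{GTZ} extended the construction to $N\times N$ matrices, so a hyperbolic $3$--manifold $M$ has such a set for every $N$. One of its elements is well understood. The \emph{principal} representation $\rho_0$, which is the $(N-1)$st symmetric power of the geometric one, satisfies
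\begin{equation}\label{principal}
\VolC(\rho_0)=\binom{N+1}{3}\VolC(M),
\end{equation}
and by a theorem of Bucher, Burger and Iozzi~\cite{BBI} it is the only representation of largest volume. One would like to know what the other elements say about the geometry of $M$.

We show that for large $N$ they reflect the lengths and rotation angles of closed geodesics. Let $\gamma_1,\dots,\gamma_m$ be disjoint simple closed geodesics with complex lengths $\cL_1,\dots,\cL_m$. Color each $\gamma_i$ by a pair of partitions, regarded as a dominant weight $\Lambda_i$ of $\SL(N,\C)$. For all large $N$ we construct an isolated boundary-unipotent representation $\rho_\Lambda$, and we prove that
\begin{equation}\label{mainformula}
\VolC(\rho_\Lambda)=\binom{N+1}{3}\VolC(M)-\pi\sum_{i=1}^m\Cas(\Lambda_i)\,\cL_i+O(1/N).
\end{equation}
Here $\Cas$ is the eigenvalue of the quadratic Casimir operator. The formula holds modulo $i\pi^2$ when the colors lie in the root lattice, and its real part holds for all colors. A single geodesic colored by the adjoint representation, for instance, contributes $-2\pi N\cL$. The geodesics need not be short, and their tubes need not be wide.

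There is a converse. Outside a tube around the link, every boundary-unipotent representation within a fixed distance of $\rho_0$ comes from a unique coloring, and this distance does not depend on $N$. The representations at distance $O(N^{-1/2})$ are exactly those with colors of bounded size. These statements are Theorems~\ref{classification} and~\ref{volume}. The $1/N$ term of \eqref{mainformula} is computed in Proposition~\ref{next}.

The converse is only local. We do not prove that every representation whose volume is within $O(N)$ of the maximum comes from closed geodesics, and we do not treat geodesics that cross. In particular we do not prove that the sets of complex volumes determine the length spectrum; see Remark~\ref{open}.

Formula \eqref{mainformula} is an analog of the Dehn filling formula of Neumann--Zagier~\cite{NZ} and Yoshida~\cite{Y}, with large rank in place of a short geodesic. For fixed $N$, deformations of the principal representation of a cusped manifold were described by Menal-Ferrer and Porti~\cite{MP}, and for $N=2$ the deformation of cone angles is due to Hodgson and Kerckhoff~\cite{HK}. We must move the logarithm of the meridian holonomy by a whole lattice vector, and the main point is that for large $N$ this is a small deformation. Flat connections on a solid torus labeled by dominant weights are known in higher spin gravity as conical surpluses~\cite{CGGR}, and they are our local models. Complex Chern--Simons theory of hyperbolic manifolds at large $N$ was studied by Gang, Kim and Lee~\cite{GKL}.

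Section~\ref{sec:cv} recalls the facts we need about complex volumes. In Sections~\ref{sec:frame} and~\ref{sec:ext} we solve the linearized problem uniformly in $N$ by lifting it to the frame bundle, where the operator no longer depends on $N$. In Section~\ref{sec:color} we use Krawtchouk polynomials to show that the local models are small. The representations are constructed and classified in Section~\ref{sec:rep}, and their complex volumes are computed in Section~\ref{sec:vol}.

\section{Boundary-unipotent representations}\label{sec:cv}

Let $G=\PSL(2,\C)$, let $\H^3=G/\SO(3)$, and let $M=\Gamma\backslash\H^3$ be a hyperbolic manifold of finite volume, with frame bundle $Y=\Gamma\backslash G$. Let $N\geq2$ and put
\[
\g=\mathfrak{sl}(N,\C),\qquad G_N=\SL(N,\C)/\langle(-1)^{N-1}\rangle.
\]
Let $\pi_N\colon G\to G_N$ be the irreducible representation, chosen unitary on $\SO(3)$, so that $\rho_0=\pi_N|_\Gamma$. The images of one half of the Pauli matrices are Hermitian matrices $K_1,K_2,K_3$, with $[K_1,K_2]=iK_3$ and cyclically. Under $\Ad\pi_N$ we have
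\[
\g=\g_1\oplus\dots\oplus\g_{N-1},\qquad \dim\g_j=2j+1.
\]
We write $\g_0$ for the scalar matrices and $|x|$ for the Hilbert--Schmidt norm.

A local section $\mathfrak f$ of $Y\to M$ trivializes the flat bundle of $\rho_0$, and the connection becomes
\[
A_0=\pi_N(\mathfrak f^{-1}d\mathfrak f)=\omega+\textstyle\sum_aK_ae^a.
\]
Here $\omega$ is induced by the Levi-Civita connection and $e^1,e^2,e^3$ is an orthonormal coframe. Integrals are taken with the orientation $e^1\wedge e^2\wedge e^3$. Gauge transformations act by $A^g=g^{-1}Ag+g^{-1}dg$.

\begin{defn}
A representation of $\Gamma$ in $G_N$ or $\PSL(N,\C)$ is \emph{boundary-unipotent} if every peripheral subgroup has unipotent image.
\end{defn}

A boundary-unipotent $G_N$--representation has a complex volume in $\C/i\pi^2\Z$, given by the Cheeger--Chern--Simons class~\cite{GTZ}. Besides \eqref{principal}, we use only the usual transgression formula for this class. Suppose $A$ and $A+a$ are flat connections on the same bundle over a compact core of $M$, and that both are strictly upper triangular in some trivialization over the boundary. Then
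\begin{equation}\label{transgression}
\VolC(A+a)-\VolC(A)=\frac i2\int\tr\bigl(a\wedge d_Aa+\tfrac23a^3\bigr)=-\frac i6\int\tr a^3.
\end{equation}
The constant can be checked for $N=2$, where the transgression form from $\omega$ to $A_0$ is $-\frac43\tr(\sum K_ae^a)^3=-2i\,e^1\wedge e^2\wedge e^3$.

For a $\PSL(N,\C)$--representation we consider only the volume, which is given by $\Vol(\rho)=\frac1{2N}\Vol(\Ad\rho)$.

\section{Forms on the frame bundle}\label{sec:frame}

Let $D=d+\ad A_0$ be the differential on forms with values in the adjoint bundle. We identify such a form with an $\SO(3)$--equivariant function $Y\to\wedge^*\C^3\otimes\g$, and we define its Sobolev norms on $Y$, by summing the squares of the norms of the matrix entries.

With this convention, an estimate for a linear operator acting entry by entry holds for matrices with the same constant. By the Cauchy--Schwarz inequality, so does an estimate $\|fg\|\leq C\|f\|\|g\|$ for products. Throughout the paper, \emph{constants denoted by $C$ or $\epsilon$ are independent of $N$}.

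\begin{lemma}\label{universal}
The operator $D+D^*$ is the restriction to equivariant functions of a first order elliptic operator on $Y$, which acts entry by entry and does not depend on $N$.
\end{lemma}

\begin{proof}
Let $H_a$ and $V_a$ be the horizontal and vertical left invariant vector fields corresponding to $K_a$ and $iK_a$. Then $D=\sum e^a\wedge(H_a+\ad K_a)$. On equivariant functions, $\ad K_a$ equals $iV_a$ plus a fixed endomorphism of $\wedge^*\C^3$. After this substitution $D$ is an $\SO(3)$--invariant operator independent of $N$. At a nonzero covector $(\xi,\eta)$ its symbol is exterior multiplication by a nonzero multiple of $\sum(\xi_a+i\eta_a)e^a$. The sum of this map and its adjoint is invertible.
\end{proof}

The operator obtained in the proof has the symbol of the Dolbeault operator of the complex manifold $Y$, whose deformation theory was studied by Ghys~\cite{Gh}.

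\begin{lemma}\label{vanishing}
Every $D$--closed $L^2$ form $f$ on $M$ is $Du$ for a form $u$, depending linearly on $f$, with $D^*u=0$ and $\|u\|_{L^2}\leq\|f\|_{L^2}$.
\end{lemma}

\begin{proof}
By the formula of Matsushima and Murakami~\cite{MM}, the Laplacian $\Delta$ of $D$ is the sum of the Laplacian of the unitary connection $\omega$ and the operator
\[
\textstyle\sum_a(\ad K_a)^2+\sum_{a,b}e^a\wedge\iota_b\,\ad[K_a,K_b].
\]
On $\g_j$--valued forms this operator is $j(j+1)$ in degrees $0$ and $3$. In degrees $1$ and $2$ its eigenvalues are $j^2$, $j^2+j+1$ and $(j+1)^2$. Hence $\Delta\geq1$. Since $M$ is complete, we can take $u=D^*\Delta^{-1}f$.
\end{proof}

\section{The exterior of a geodesic link}\label{sec:ext}

Fix disjoint oriented simple closed geodesics $\gamma_1,\dots,\gamma_m$, and let $L$ be their union. Choose embedded tubes of a common radius $r>0$ around them and embedded horoball neighborhoods of the cusps, all with disjoint closures. Let $X$ be the compact manifold that remains when these are removed. Constants may depend on $M$, $L$ and $X$.

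Each boundary torus $T$ is covered by an orbit of a complex one-parameter subgroup of $G$. We can therefore write
\[
T=\C/(2\pi i\Z+\cL\Z),\qquad \ell=\operatorname{Re}\cL>0,
\]
with coordinate $\zeta=t+i\theta$. We call the loop $2\pi i$ the \emph{meridian}. In an invariant frame we have $A_0|_T=J\,d\zeta$ for a constant matrix $J$, and we always use this frame on $T$.

For a tube, $\cL$ is the complex length of the core. We choose the frame whose image under $\pi_N$ is, up to left translation, $e^{\zeta K_3}e^{-rK_2}$. Then
\begin{equation}\label{Jtube}
J=e^{rK_2}K_3e^{-rK_2}=\cosh r\,K_3+i\sinh r\,K_1.
\end{equation}
Letting $r$ vary, we find $(e^1,e^2,e^3)=(-\sinh r\,d\theta,-dr,\cosh r\,dt)$, so the boundary of the tube is oriented by $dt\wedge d\theta$.

Put $E_\pm=K_3\pm iK_1$. These are raising and lowering operators for $K_2$. For a cusp we choose the frame so that $J$ is a multiple of $E_+$. In both cases
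\begin{equation}\label{Jform}
J=c_+E_++c_-E_-,\qquad |c_-|<|c_+|,
\end{equation}
with $c_\pm$ independent of $N$. Let $Z(x)$ denote the centralizer of $x$ in $\g$, and put $\mathfrak s=Z(E_-)$. By Kostant's theorem~\cite{Ko}, every element of $J+\mathfrak s$ is regular, and every characteristic polynomial of trace zero belongs to exactly one of them.

Fix an integer $s\geq5$. We write $\|\cdot\|_s$ for the $H^s$ norm over $X$ and $|\cdot|_*$ for the $H^{s+1/2}$ norm over $\partial X$, both taken on the frame bundle. Both are algebra norms up to a constant, and $H^s\subset C^1$. For a constant $x=\sum x_j$ with $x_j\in\g_j$, the quantity $|x|_*^2$ is uniformly equivalent to $\sum(1+j)^{2s+1}|x_j|^2$.

Averaging a scalar extension operator over $\SO(3)$ gives an operator $\mathcal E$ that extends sections and forms from $\partial X$ to $X$, with $\|\mathcal E\xi\|_{s+1}\leq C|\xi|_*$. Restriction of a form to $\partial X$ always means pullback. We write $\langle f\rangle$ for the mean of a function on $T$. By Fourier series, $\dbar$ has a $|\cdot|_*$--bounded inverse on functions of mean zero.

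\subsection{The boundary matrices}
For a tube, the projections onto the eigenspaces of $J$ are exponentially large in $N$. We use the next lemma in place of diagonalization.

\begin{lemma}\label{splitting}
Every matrix $\alpha$ can be written as $\alpha=[J,\xi]+\beta$, where $\xi\in\g$ and $\beta\in\mathfrak s\oplus\g_0$ depend linearly on $\alpha$ and $|\xi|_*+|\beta|_*\leq C|\alpha|_*$. If $\alpha\in[J,\g]$, then $\beta=0$.
\end{lemma}

\begin{proof}
It suffices to treat each $\g_j$ with $j\geq1$, uniformly in $j$. Choose an orthonormal basis $v_{-j},\dots,v_j$ with
\[
[E_+,v_n]=w_nv_{n+1},\qquad [E_-,v_{n+1}]=w_nv_n,\qquad w_n=\sqrt{(j-n)(j+n+1)}.
\]
Put $\xi_j=\xi_{j+1}=0$, and solve $c_+w_n\xi_n+c_-w_{n+1}\xi_{n+2}=\alpha_{n+1}$ for $n=j-1,\dots,-j$. This gives
\[
\xi_n=\sum_{l\geq0,\ n+2l<j}\Bigl(-\frac{c_-}{c_+}\Bigr)^l\,\frac{\alpha_{n+2l+1}}{c_+w_{n+2l}}\,\prod_{k=0}^{l-1}\frac{w_{n+2k+1}}{w_{n+2k}}.
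\]
The square of the $k$th factor is at most $(k+2)/(k+1)$, so the product is at most $\sqrt{l+1}$. Also $w_{n+2l}\geq\sqrt{2j}$. By \eqref{Jform} and Young's inequality, $|\xi|\leq Cj^{-1/2}|\alpha|$. The remainder is
\[
\beta=(\alpha_{-j}-c_-\sqrt{2j}\,\xi_{1-j})\,v_{-j}\in\mathfrak s,
\]
so $|\beta|\leq C|\alpha|$. Finally, $\ad J$ is singular on $\g_j$, so its image does not contain $v_{-j}$. This proves the last statement.
\end{proof}

\begin{cor}\label{perturb}
There is $\epsilon>0$ such that the following hold for $b\in\g$ with $|b|_*\leq\epsilon$.
\begin{enumerate}[(i)]
\item There are $b'\in\mathfrak s$ and a matrix $\eta$ with $(1+\eta)^{-1}(J+b)(1+\eta)=J+b'$ and $|\eta|_*+|b'|_*\leq C|b|_*$.
\item There is a linear isomorphism $\sigma\mapsto\sigma'$ from $Z(J)$ to $Z(J+b)$ with $|\sigma'-\sigma|_*\leq C|b|_*|\sigma|_*$. In particular $J+b$ is regular.
\end{enumerate}
\end{cor}

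\begin{proof}
The equation in (i) is $[J,\eta]-b'=\eta b'-b-b\eta$. By Lemma~\ref{splitting} and the contraction principle it has a solution of the required size with $b'\in\mathfrak s\oplus\g_0$. Taking traces shows that $b'\in\mathfrak s$.

For (ii), let $\sigma'\in Z(J+b)$. Applying the lemma to $[J,\sigma']=-[b,\sigma']$ gives $\xi$ with $\sigma'-\xi\in Z(J)$ and $|\xi|_*\leq C|b|_*|\sigma'|_*$. The map $\sigma'\mapsto\sigma'-\xi$ is thus injective. It is bijective because $\dim Z(J+b)\geq N-1=\dim Z(J)$.
\end{proof}

\subsection{The linear problem}

\begin{prop}\label{linear}
There are linear operators $P$ and $Q$ on forms of class $H^s$ over $X$ with the following properties.
\begin{enumerate}[(i)]
\item If $f$ is a $3$--form, then $DPf=f$, $(Pf)|_{\partial X}=0$ and $\|Pf\|_s\leq C\|f\|_s$.
\item If $f$ is a $2$--form with $Df=0$ and $f|_{\partial X}=0$, then $DQf=f$. On each boundary torus, $(Qf)|_T=\sigma_T\,dt$ with $\sigma_T\in Z(J)$ constant. Moreover $\|Qf\|_s+\sum_T|\sigma_T|_*\leq C\|f\|_s$.
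\end{enumerate}
\end{prop}

\begin{proof}
In both cases the extension of $f$ by zero is a closed $L^2$ form on $M$. Let $u$ be its primitive from Lemma~\ref{vanishing}, so that $(D+D^*)u=f$. By Lemma~\ref{universal}, each matrix entry of $u$ solves one fixed first order elliptic system, whose right hand side is of class $H^s$ on either side of $\partial X$. Interior regularity puts $u$ and its tangential derivatives of order at most $s$ in $H^1_{\mathrm{loc}}$. The equation then controls the normal derivatives on each side. Thus $u$ is continuous, is locally of class $H^{s+1}$ up to the boundary on each side, and satisfies
\[
\|u\|_{s+1}+\bigl|u|_{\partial X}\bigr|_*\leq C\|f\|_s.
\]

Let $T$ bound the tube or cusp $U$, and let $\eta\in Z(J)$. Then $\eta$ is a flat section over $T$, and it extends over $U$. The scalar form $\tr(\eta u)$ is closed on $U$. We claim that its integral over $T$ in case (i), and over the meridian in case (ii), is zero. For a tube this is Stokes' theorem. In a cusp, $\eta$ is a sum of highest weight vectors and hence is bounded. So $\tr(\eta u)$ is square integrable, and a closed square integrable form on a cusp has no periods.

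In case (i), write $u|_T=w\,d\bar\zeta\wedge d\zeta$. By the claim, $\langle w\rangle$ is orthogonal to $Z(J)$ for the trace form, so it lies in $[J,\g]$. Lemma~\ref{splitting} gives a constant $\xi$ with $[J,\xi]=\langle w\rangle$. The form
\[
\nu=\dbar^{-1}(w-\langle w\rangle)\,d\zeta-\xi\,d\bar\zeta
\]
satisfies $D\nu=u|_T$ and $|\nu|_*\leq C\|f\|_s$. Put $Pf=u-D\mathcal E\nu$.

In case (ii), the form $u|_T=v\,d\zeta+w\,d\bar\zeta$ is closed. Let $\xi_1=\dbar^{-1}(w-\langle w\rangle)$. Then $u|_T-D\xi_1=v'\,d\zeta+\langle w\rangle\,d\bar\zeta$, where $\langle v'\rangle=\langle v\rangle$ and $\dbar v'=[J,\langle w\rangle]$. The left side of the last equation has mean zero and the right side is constant, so both vanish. Hence
\[
u|_T-D\xi_1=\alpha\,d\zeta+\sigma_T\,dt,\qquad \alpha=\langle v-w\rangle,\quad \sigma_T=2\langle w\rangle\in Z(J).
\]
By the claim, $\alpha$ is orthogonal to $Z(J)$. So Lemma~\ref{splitting} gives a constant $\xi_2$ with $D\xi_2=\alpha\,d\zeta$. Put $Qf=u-D\mathcal E(\xi_1+\xi_2)$.
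\end{proof}

\section{Colorings}\label{sec:color}

A \emph{dominant weight} is a vector $\Lambda\in\R^N$ with sum zero whose successive differences $n_1,\dots,n_{N-1}$, each entry minus the next, are nonnegative integers. It lies in the root lattice if its entries are integers. With $\delta=(\frac{N-1}2,\frac{N-3}2,\dots,\frac{1-N}2)$ and the standard inner product, put
\[
\Cas(\Lambda)=(\Lambda,\Lambda+2\delta),\qquad |\Lambda|=\textstyle\sum_kn_k\min(k,N-k).
\]
We call $|\Lambda|$ the \emph{size} of $\Lambda$. Since $2(\delta,\Lambda)=\sum n_kk(N-k)$, we have
\begin{equation}\label{size}
\Cas(\Lambda)\geq N|\Lambda|/2.
\end{equation}

For large $N$, a pair of partitions $(\lambda,\mu)$ defines a dominant weight, namely the vector $(\lambda_1,\lambda_2,\dots,0,\dots,-\mu_2,-\mu_1)$ minus its mean. Its size is $|\lambda|+|\mu|$, and all weights of bounded size arise this way. It lies in the root lattice if and only if $|\lambda|=|\mu|$. With $\kappa(\lambda)=\sum_k\lambda_k(\lambda_k-2k+1)$ we have
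\begin{equation}\label{casimir}
\Cas(\Lambda)=N(|\lambda|+|\mu|)+\kappa(\lambda)+\kappa(\mu)-\frac{(|\lambda|-|\mu|)^2}N.
\end{equation}

\begin{defn}
A \emph{coloring} of $L$ assigns a dominant weight $\Lambda_i$ to each $\gamma_i$. For $J$ as in \eqref{Jtube} and a dominant weight $\Lambda$, let $b_\Lambda$ be the element of $\mathfrak s$ for which the eigenvalues of $J+b_\Lambda$ are the entries of $\delta+\Lambda$.
\end{defn}

The eigenvalues of $J$ itself are the entries of $\delta$. The next result says that the outermost ones can be moved by whole integers with a perturbation that tends to zero.

\begin{prop}\label{small}
If $\Lambda$ is given by a fixed pair of partitions, then $|b_\Lambda|_*=O(N^{-1/2})$.
\end{prop}

\begin{proof}
By Corollary~\ref{perturb}(i) it suffices to find any $b\in\g$ of this size for which $J+b$ has the right eigenvalues. We obtain one from a Christoffel transform~\cite[\S2.5]{Sz} of the Krawtchouk polynomials.

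Let $k_1=\mu_1$, $k_2=\lambda_1$ and $k=k_1+k_2$. We may assume that $k\geq1$. Put $d=N-1+k$ and $h=1/d$. After a translation, the required eigenvalues are the integers $0,\dots,d$ with $k$ of them omitted. The omitted points have the form $x_1,\dots,x_{k_1}$ and $d-x'_1,\dots,d-x'_{k_2}$, where the $x_l$ and $x'_l$ do not depend on $N$.

Put $p=-\sinh^2(r/2)$ and $q=\cosh^2(r/2)$, so that $p+q=1$. The monic Krawtchouk polynomials~\cite[\S9.11]{KLS} satisfy
\[
xP_n=P_{n+1}+\bigl(p(d-n)+qn\bigr)P_n+pq\,n(d+1-n)P_{n-1},
\]
and $P_{d+1}=x(x-1)\cdots(x-d)$. Write $d^{\underline n}=d(d-1)\cdots(d-n+1)$. For an integer $0\leq x\leq d$ we have
\[
P_n(x)=d^{\underline n}(-p)^n\sum_{l=0}^x\binom xl\frac{n^{\underline l}}{d^{\underline l}}(-p)^{-l}.
\]
Exchanging $p$ and $q$ turns $P_n(x)$ into $(-1)^nP_n(d-x)$. So the value of $P_n$ at an omitted point is $d^{\underline n}z^nf(nh,h)$, where $f(y,h)$ is analytic and
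\[
\bigl(z,f(y,0)\bigr)=\bigl(-p,(1-y/p)^{x_l}\bigr)\quad\text{or}\quad\bigl(q,(1-y/q)^{x'_l}\bigr).
\]
In this proof, analytic means analytic in $(y,h)$ near $[0,1]\times\{0\}$ and independent of $N$.

Let $\tau$ be the shift $y\mapsto y+h$. We look for a monic polynomial $c(S)=\sum_{l=0}^kc_l(y,h)S^l$ such that $\sum_lc_lz^l\tau^lf=0$ for each omitted point. For $h\neq0$, every monic polynomial of degree $k$ can be written uniquely as
\[
c(S)=(S+p)^{k_1}(S-q)^{k_2}\Bigl(1+\sum_{l=1}^{k_1}\frac{a_lh^l}{(S+p)^l}+\sum_{l=1}^{k_2}\frac{a'_lh^l}{(S-q)^l}\Bigr).
\]
Divide the equations with $z=-p$ by $h^{k_1}$ and those with $z=q$ by $h^{k_2}$. The result is a linear system for the $a_l$ and $a'_l$ with analytic coefficients. At $h=0$ it splits into the two systems
\[
(-p\partial_y)^{k_1}f+\sum_la_l(-p\partial_y)^{k_1-l}f=0,\qquad
(q\partial_y)^{k_2}f+\sum_la'_l(q\partial_y)^{k_2-l}f=0.
\]
Up to nonzero constants, their determinants are Wronskians of distinct powers of $1-y/p$ and of $1-y/q$. These do not vanish on $[0,1]$, because $p<0$ and $q>1$. So for small $h$ the system is nonsingular, the $c_l$ are analytic, and at $h=0$ they are the constant coefficients of $(S+p)^{k_1}(S-q)^{k_2}$.

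For $0\leq n\leq N$ put
\[
Q_n=\sum_{l=0}^kc_l(nh,h)\,(d-n-l)^{\underline{k-l}}\,P_{n+l}.
\]
This polynomial is monic of degree $n+k$ and vanishes at the omitted points. Also $Q_N=P_{d+1}$. For $n<N$ we claim that $xQ_n=Q_{n+1}+B_nQ_n+U_nQ_{n-1}$, where, with $y=nh$,
\begin{align*}
B_n&=p(N-1-n)+q(n+k)+(N-n)c_{k-1}(y,h)-(N-n-1)c_{k-1}(y+h,h),\\
U_n&=pq\,n(N-n)\,c_0(y,h)/c_0(y-h,h).
\end{align*}
Indeed, these values match the coefficients of $P_{n+k}$ and $P_{n-1}$. The difference of the two sides is then a combination of $P_n,\dots,P_{n+k-1}$ that vanishes at the omitted points, and it is zero by nonsingularity.

The tridiagonal matrix of this recurrence represents multiplication by $x$, modulo $P_{d+1}$, on the polynomials vanishing at the omitted points. Its eigenvalues are therefore the remaining $N$ points. Since the $c_l(y,0)$ are constant, with $c_{k-1}(y,0)=k_1p-k_2q$ and $c_0(y,0)\neq0$, we have
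\[
B_n=p(N-1-n)+qn+k_1+h\phi(y,h),\qquad U_n=pq\,n(N-n)\bigl(1+h^2\psi(y,h)\bigr)
\]
with $\phi$ and $\psi$ analytic.

Now use the basis in which $K_3+\frac{N-1}2$ is diagonal with entries $n=0,\dots,N-1$. By \eqref{Jtube}, the matrix $J+\frac{N-1}2$ is tridiagonal. Its diagonal entries are $p(N-1-n)+qn$, and the products of opposite off-diagonal entries are $pq\,n(N-n)$. Put $K_\pm=K_1\pm iK_2$ and $\mathbf y=h(K_3+\frac{N-1}2)$. We may then take $b$ to be the traceless part of
\[
h\Bigl(\phi(\mathbf y,h)+\tfrac i2\sinh r\;\psi(\mathbf y,h)\,hK_+\Bigr).
\]

It remains to estimate $b$. Consider finite sums of products of $hK_\pm$ and analytic functions of $(\mathbf y,h)$. Each such expression has operator norm $O(1)$. The class is closed under $\ad K_3$ and $\ad K_\pm$, since
\[
[K_\pm,\phi(\mathbf y,h)]=\frac{\phi(\mathbf y\mp h,h)-\phi(\mathbf y,h)}h\,hK_\pm,\qquad [K_+,hK_-]=2\mathbf y-1+kh.
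\]
So any fixed power of $\sum_a(\ad K_a)^2$ takes $b$ to a matrix of operator norm $O(1/N)$, and hence of Hilbert--Schmidt norm $O(N^{-1/2})$. As $\sum_a(\ad K_a)^2=j(j+1)$ on $\g_j$, this gives $|b|_*=O(N^{-1/2})$.
\end{proof}

\section{The representation of a colored link}\label{sec:rep}

\begin{defn}
\emph{Boundary data} $b$ consist of a matrix $b_T\in\g$ for each boundary torus, such that $b_T=0$ on the cusps and $\exp(2\pi i(J+b_T))$ is scalar on the tubes. A \emph{$b$--form} is a $1$--form $a$ on $X$ such that $a,Da\in H^s$ and
\[
a|_T=b_T\,d\zeta+\sigma_T\,dt
\]
for constants $\sigma_T\in Z(J+b_T)$. It is \emph{flat} if $F(a)=Da+a\wedge a$ is zero.
\end{defn}

For every $b$--form, $F(a)|_{\partial X}=0$. The holonomies of $A_0+a$ along the two generators of $\pi_1(T)$ are
\begin{equation}\label{holonomy}
\exp\bigl(2\pi i(J+b_T)\bigr)\quad\text{and}\quad\exp\bigl(\cL(J+b_T)+\ell\sigma_T\bigr).
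\end{equation}
On a cusp, $J$ is regular nilpotent and $\sigma_T$ is a polynomial in $J$ without constant term. The holonomy of a flat $b$--form is therefore a boundary-unipotent representation $\Gamma\to\PSL(N,\C)$. We call such a representation \emph{isolated} if its conjugacy class is open among the boundary-unipotent representations.

\begin{prop}\label{nonlinear}
There is $\epsilon>0$ such that the following hold for boundary data with $|b|_*\leq\epsilon$.
\begin{enumerate}[(i)]
\item There is a flat $b$--form with $\|a\|_s\leq C|b|_*$.
\item A flat $b$--form with $\|a\|_s\leq2\epsilon$ has isolated holonomy.
\item Any two flat $b$--forms of norm at most $\epsilon$ have conjugate holonomies.
\end{enumerate}
\end{prop}

\begin{proof}
With the notation of Proposition~\ref{linear} and Corollary~\ref{perturb}(ii), put $Q_bf=Qf+\mathcal E((\sigma'_T-\sigma_T)\,dt)$. For a $2$--form $F$ with $F,DF\in H^s$ and $F|_{\partial X}=0$, put
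\[
RF=Q_b(F-PDF).
\]
The boundary values of $RF$ lie in $Z(J+b_T)\,dt$. If $DF=-[a,F]$ with $\|a\|_s\leq1$, then
\begin{equation}\label{almostinverse}
\|RF\|_s\leq C\|F\|_s,\qquad \|F-DRF\|_s\leq C(|b|_*+\|a\|_s)\|F\|_s.
\end{equation}

Given a $b$--form $a_0$, define $b$--forms $a_{n+1}=a_n-RF_n$, where $F_n=F(a_n)$. We have the Bianchi identity $DF_n=-[a_n,F_n]$, and
\[
F_{n+1}=(F_n-DRF_n)-[a_n,RF_n]+RF_n\wedge RF_n.
\]
By \eqref{almostinverse},
\[
\|F_{n+1}\|_s\leq C\bigl(|b|_*+\|a_n\|_s+\|F_n\|_s\bigr)\|F_n\|_s.
\]
If $|b|_*$, $\|a_0\|_s$ and $\|F_0\|_s$ are below a fixed threshold, induction gives $\|F_n\|_s\leq2^{-n}\|F_0\|_s$. The sequence then converges to a flat $b$--form within $C\|F_0\|_s$ of $a_0$. Taking $a_0=\mathcal E(b_T\,d\zeta)$ proves (i).

To prove (ii), let $D_a=D+\ad a$ and use cohomology with coefficients in the resulting flat bundle. Suppose $f$ is a $2$--form with $D_af=0$ and $f|_{\partial X}=0$. Then $f-D_aRf$ has the same properties, and by \eqref{almostinverse} it has at most half the norm. Summing a geometric series shows that $f$ has a $D_a$--primitive with boundary values in $Z(J+b_T)\,dt$. Let $W\subset H^1(\partial X)$ be the subspace represented by such boundary values. We have shown that the connecting map $W\to H^2(X,\partial X)$ is onto.

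The algebra $Z(J+b_T)$ is abelian and so consists of flat sections over $T$. Also $\dim H^1(T)=2\dim H^0(T)$. Let $I$ be the image of $H^1(X)$ in $H^1(\partial X)$. By Poincar\'e duality,
\[
\dim W\leq\tfrac12\dim H^1(\partial X)=\dim I\leq\dim H^1(X)=\dim H^2(X,\partial X)\leq\dim W.
\]
Equality holds throughout. Since $I$ is the kernel of the connecting map,
\begin{equation}\label{transverse}
H^1(X)\cong I,\qquad H^1(\partial X)=I\oplus W.
\end{equation}
On a tube, the part of $W$ in $H^1(T)$ extends over the solid torus, and by its dimension it contains every class that does. On a cusp, the meridian has fixed space $Z(J)$, so the part of $W$ in $H^1(T)$ contains every class that vanishes on the meridian. By \eqref{transverse}, a class in $H^1(M)$ that vanishes on the cusp meridians restricts to zero on $X$. It is then zero, because $\pi_1(X)\to\Gamma$ is onto.

Consider the representations of $\Gamma$ that send the cusp meridians to regular unipotent elements. We have shown that their Zariski tangent space at the holonomy of $a$ consists of coboundaries. As in Weil~\cite{We}, the conjugacy class is therefore open among them. All nearby boundary-unipotent representations are of this kind, which proves (ii).

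For (iii), join the two forms by a line segment. It consists of $b$--forms with curvature $O(\epsilon^2)$. The iteration converges uniformly on the segment and fixes its endpoints. It thus gives a continuous path of flat $b$--forms of norm at most $2\epsilon$. By (ii), the conjugacy class is constant along this path.
\end{proof}

\begin{defn}
For $\rho\colon\Gamma\to\PSL(N,\C)$, let $\dist(\rho)$ be the infimum of $\|a\|_6$ over the flat connections $A_0+a$ on $X$ whose holonomy is conjugate to the pullback of $\rho$.
\end{defn}

\begin{thm}\label{classification}
There are $\epsilon,C>0$, independent of $N$, with the following properties.
\begin{enumerate}[(i)]
\item Let $\rho$ be boundary-unipotent with $\dist(\rho)<\epsilon$. There is a unique coloring $(\Lambda_i)$ such that, up to a common factor, the eigenvalues of $\rho(\gamma_i)$ are
\begin{equation}\label{eigenvalues}
\exp\bigl(\cL_i(\delta+\Lambda_i)_k+e_{ik}\bigr),\qquad |e_{ik}|\leq C\dist(\rho),\quad k=1,\dots,N.
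\end{equation}
Its colors satisfy $|\Lambda_i|\leq C\sqrt N\dist(\rho)$.
\item Such a representation is isolated, and is determined up to conjugacy by its coloring. We denote it by $\rho_\Lambda$.
\item Every coloring by fixed pairs of partitions occurs for all large $N$, and then $\dist(\rho_\Lambda)=O(N^{-1/2})$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $s=5$, and let $A_0+a$ represent $\rho$ with $\|a\|_6<\epsilon$. We first put the boundary values in normal form. Write $a|_T=v\,d\zeta+w\,d\bar\zeta$, so that $|v|_*+|w|_*\leq C\|a\|_6$. By the contraction principle, the equation
\[
g=1+\dbar^{-1}\bigl(g\langle wg\rangle-wg\bigr)
\]
has a matrix-valued solution on $T$ with $\langle g\rangle=1$ and $|g-1|_*\leq C\|a\|_6$. The gauge transformation $g$ turns the connection into $u\,d\zeta+w_0\,d\bar\zeta$, where
\[
w_0=\langle wg\rangle,\qquad gu=\partial_\zeta g+(J+v)g.
\]
Flatness says that $\dbar u+[w_0,u]=0$. Since $w_0$ is a small constant, the nonconstant Fourier coefficients of $u$ vanish. So $u$ is constant and commutes with $w_0$, and taking means gives $u=J+\langle vg\rangle$.

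After discarding traces, the connection on $T$ is $(J+b_T)\,d\zeta+\sigma_T\,dt$, with $b_T$ and $\sigma_T$ the traceless parts of $\langle vg\rangle-w_0$ and $2w_0$. By Corollary~\ref{perturb}(i), a further small gauge transformation makes $b_T\in\mathfrak s$. Extend the difference of the combined gauge transformation and the identity by $\mathcal E$. We obtain a flat connection $A_0+a'$ representing $\rho$, with these boundary values and with
\begin{equation}\label{normalbound}
\|a'\|_5+|b|_*\leq C\|a\|_6.
\end{equation}
In particular the eigenvalues of $\sigma_T$ are $O(\|a\|_6)$.

Now use \eqref{holonomy}. On a cusp both holonomies are unipotent. The first shows that the eigenvalues of $J+b_T$ differ by integers. The moduli of the eigenvalues of the second show that these integers are $O(\epsilon)$, hence zero. Thus $J+b_T$ is nilpotent, and $b_T=0$ by Kostant's theorem.

On the tube around $\gamma_i$ the first holonomy is scalar. So $J+b_T$ is diagonalizable, and its eigenvalues differ by integers. They are distinct because $J+b_T$ is regular. Hence $b_T=b_{\Lambda_i}$ for a dominant weight $\Lambda_i$. The second holonomy gives \eqref{eigenvalues}, with error at most $C\|a\|_6$. For small $\epsilon$ this determines $\Lambda_i$, since the successive differences of $\delta+\Lambda_i$ are integers. We also have
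\[
\Cas(\Lambda_i)=\tr(J+b_T)^2-\tr J^2\leq2|J||b_T|+|b_T|^2\leq CN^{3/2}\|a\|_6.
\]
Using \eqref{size} and taking the infimum over $a$ proves (i).

The form $a'$ is a flat $b$--form, and $b$ depends only on the coloring. So (ii) follows from Proposition~\ref{nonlinear}. Part (iii) follows from Propositions~\ref{small} and~\ref{nonlinear}(i), applied with $s=6$.
\end{proof}

\section{The complex volume}\label{sec:vol}

Write $\ell_i=\operatorname{Re}\cL_i$. For a $b$--form, let $b_i$ and $\sigma_i$ be its boundary constants on the tube around $\gamma_i$.

\begin{thm}\label{volume}
Every representation $\rho_\Lambda$ in Theorem~\ref{classification} satisfies
\[
\Bigl|\Vol(\rho_\Lambda)-\binom{N+1}3\Vol(M)+\pi\sum_i\Cas(\Lambda_i)\,\ell_i\Bigr|\leq C\dist(\rho_\Lambda)^2.
\]
If all the colors lie in the root lattice, then $\rho_\Lambda$ has a boundary-unipotent lift to $G_N$ for which, modulo $i\pi^2$,
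\[
\VolC(\rho_\Lambda)=\binom{N+1}3\VolC(M)-\pi\sum_i\Cas(\Lambda_i)\,\cL_i+E,\qquad |E|\leq C\dist(\rho_\Lambda)^2.
\]
\end{thm}

\begin{proof}
Represent $\rho_\Lambda$ by a flat $b$--form $a$. Assume first that the colors lie in the root lattice. We extend $A_0+a$ over each tube as a flat connection on the original $G_N$--bundle, and compute its contribution to \eqref{transgression}. The computation is of the kind made by Kirk and Klassen~\cite{KK}. We drop the index $i$ while doing it.

Write $\zeta=\cL x+i\varphi$, with $x\in\R/\Z$ and $\varphi\in\R/2\pi\Z$. The gauge transformation $e^{-i\varphi J}$ turns $A_0|_T$ into $\cL J\,dx$. The new frame is parallel along meridians, so it extends over the tube $U=S^1\times D^2$, with $A_0=\cL J\,dx$ throughout. In this frame $(A_0+a)|_T=(B\,dx)^g$, where
\[
B=\cL(J+b)+\ell\sigma,\qquad g(\varphi)=e^{i\varphi(J+b)}e^{-i\varphi J}.
\]
Since the color has integer entries, $g$ is a closed loop in $\SL(N,\C)$. Extend it over $D^2$, and extend the connection over $U$ as $(B\,dx)^g$. This gives the lift to $G_N$. On $U$ we now have
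\[
a=(g^{-1}Bg-\cL J)\,dx+g^{-1}dg.
\]
Using $d(g^{-1}dg)=-(g^{-1}dg)^2$ and $d(dg\,g^{-1})=(dg\,g^{-1})^2$, we find
\[
-\tfrac13\tr a^3=d\Bigl(dx\wedge\tr\bigl(B\,dg\,g^{-1}+\cL J\,g^{-1}dg\bigr)\Bigr).
\]
The boundary of $U$ is oriented by $dx\wedge d\varphi$, and there $dg=ie^{i\varphi(J+b)}\,b\,e^{-i\varphi J}d\varphi$. Since $B$ commutes with $J+b$, Stokes' theorem gives
\[
-\frac13\int_U\tr a^3=2\pi i\bigl(\tr(Bb)+\cL\tr(Jb)\bigr)=2\pi i\bigl(\cL\Cas(\Lambda)+\ell\tr(\sigma b)\bigr).
\]

On a cusp torus both connections take values in $Z(J)$, which is conjugate to an algebra of strictly upper triangular matrices. So \eqref{transgression} applies, and we obtain the exact formula
\begin{equation}\label{exact}
\VolC(\rho_\Lambda)-\VolC(\rho_0)=-\pi\sum_i\Cas(\Lambda_i)\cL_i-\pi\sum_i\ell_i\tr(\sigma_ib_i)-\frac i6\int_X\tr a^3.
\end{equation}
The last two terms are $O(\|a\|_5^2)$ and $O(\|a\|_5^3)$. The result now follows from \eqref{principal} and \eqref{normalbound}.

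For arbitrary colors, $\Ad g$ is still a closed loop in the simply connected group $\SL(\g)$. The same computation applies to $\Ad\rho_\Lambda$, with every term multiplied by $2N$. So the real part of \eqref{exact} holds in general.
\end{proof}

Together with Theorem~\ref{classification}(iii), this proves \eqref{mainformula}.

\begin{ex}\label{examples}
Let $\gamma$ be any simple closed geodesic, with complex length $\cL$ and length $\ell$. By \eqref{casimir}, the color $\lambda=\mu=(1)$ gives representations $\rho_N$ with
\[
\VolC(\rho_N)=\binom{N+1}3\VolC(M)-2\pi N\cL+O(1/N).
\]
Their volumes reflect the length of $\gamma$, and their Chern--Simons invariants reflect its rotation angle. For the manifolds of Chinburg and Reid~\cite{CR}, whose closed geodesics are all simple, every primitive complex length appears in this way.

The color $\lambda=(1)$, $\mu=\emptyset$ lowers the volume by $\pi N\ell+O(1/N)$. If $M$ is closed, a shortest closed geodesic is simple. So the gap below the maximal volume in~\cite{BBI} is at most $\pi N\operatorname{sys}(M)+O(1/N)$.
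\end{ex}

\subsection{The term of order $1/N$}
The main term of \eqref{mainformula} treats the components of $L$ separately. The next term depends on how they lie in $M$.

Let $\Pi_j$ be the orthonormal polynomials, with positive leading coefficients, for the counting measure on the entries of $\delta$. For $J$ as in \eqref{Jtube}, the matrix $z_j=\Pi_j(J)$ spans $Z(J)\cap\g_j$ and has $\tr z_j^2=1$. Apply \eqref{transverse} with $a=b=0$. It shows that for each $u\in\C^m$ there is a unique class in $H^1(X;\g_j)$ that restricts to an element of $W$ on the cusps and to a class of the form $z_j(u_i\,d\zeta+v_i\,dx)$ on the $i$th tube. Define an $m\times m$ matrix $H_j$ by $v=H_ju$. It depends only on $M$, $L$ and $j$.

\begin{prop}\label{next}
Color $\gamma_i$ by a fixed pair $(\lambda^i,\mu^i)$, and let $q_j\in\Z^m$ have entries $|\lambda^i|-(-1)^j|\mu^i|$. The error term in \eqref{mainformula} is
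\[
-\frac\pi N\sum_{j=1}^\infty(2j+1)\,q_j^{\mathsf T}H_jq_j+o(1/N),
\]
where the series converges absolutely. For colors outside the root lattice this holds for the real parts.
\end{prop}

\begin{proof}
Take $s=5$ and a flat $b$--form with $\|a\|_6=O(N^{-1/2})$. By Corollary~\ref{perturb}(ii), each $\sigma_T$ is within $O(1/N)$ of $Z(J)$ in the norm $|\cdot|_*$. Subtracting the extension of this difference from $a$ gives a form $a_1$ with $Da_1|_{\partial X}=0$ and $\|Da_1\|_s=O(1/N)$. The form $a_1-QDa_1$ is $D$--closed. Its boundary values are $b_T\,d\zeta+\bar\sigma_T\,dt$, with $\bar\sigma_T\in Z(J)$ and $|\bar\sigma_T-\sigma_T|_*=O(1/N)$.

Let $u^{(j)}\in\C^m$ have entries $\tr(z_jb_i)$. Then $b_i\equiv\sum_ju^{(j)}_iz_j$ modulo $[J,\g]$. By the definition of $H_j$,
\[
\sum_i\ell_i\tr(\sigma_ib_i)=\sum_i\ell_i\tr(\bar\sigma_ib_i)+O(N^{-3/2})=\sum_{j<N}(u^{(j)})^{\mathsf T}H_ju^{(j)}+O(N^{-3/2}).
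\]
The $j$th summand is the trace pairing of the $\g_j$--components of $\ell_i\bar\sigma_i$ and $b_i$, summed over $i$. It is therefore $O(j^{-2}N^{-1})$, uniformly in $j$.

Now fix $j$. The coefficients of $\sqrt N\,\Pi_j(Ny/2)$ converge to those of $\sqrt{2j+1}$ times the Legendre polynomial, whose values at $y=\pm1$ are $(\pm1)^j$. Let $\Phi$ be a primitive of $\Pi_j$. Since $J$ has operator norm $O(N)$, expanding in powers of $b_i$ gives
\[
u^{(j)}_i=\tr\Phi(J+b_i)-\tr\Phi(J)+O(N^{-5/2}).
\]
We evaluate the traces on the eigenvalues. The common shift by $O(1/N)$ is negligible, because $\sum_k\Pi_j(\delta_k)=0$. The shifts at the two ends give $\sqrt N\,u^{(j)}\to\sqrt{2j+1}\,q_j$. The proposition follows from \eqref{exact} and dominated convergence.
\end{proof}

\begin{remark}\label{open}
For closed $M$ we expect that every representation with volume within $O(N)$ of the maximum comes from a colored collection of closed geodesics, possibly with crossings. The second largest volume would then be $\binom{N+1}3\Vol(M)-\pi N\operatorname{sys}(M)+o(N)$, and the top of the set of volumes would determine the semigroup generated by the lengths of closed geodesics. This would require an estimate that deduces closeness of flat connections from closeness of volumes, uniformly in $N$. We have not obtained such an estimate.
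\end{remark}

\end{document}
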